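\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\myRe{\operatorname{Re}}
\newcommand\myIm{\operatorname{Im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diag{\operatorname{diag}}
\newcommand\wt{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Distance to reflectionless potentials]
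{Distance to reflectionless potentials and quantitative stability of the
Lieb--Thirring inequality with exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the deficit in the sharp one-dimensional Lieb--Thirring inequality
with exponent $3/2$ controls the fourth power of the distance to the reflectionless
potentials, with a constant independent of the number of bound states, and that no
power below $5/2$ is admissible. We deduce a quantitative form of Kotani's theorem
on the positive half-line, and a uniform H\"older stability estimate for the
soliton solutions of the Korteweg--de Vries equation that cannot be improved to a
Lipschitz one.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to estimate, in terms of spectral data alone, how far
the potential of a Schr\"odinger operator
\[
  T_q:=-\frac{d^2}{dx^2}+q(x)
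\]
on the line is from being reflectionless. The estimate holds for every real
$q\in L_2(\bR)$, however many bound states $T_q$ has.

Reflectionless potentials with finitely many bound states were found in closed form
by Kay and Moses~\cite{KayMos}. They are the profiles of the $N$-soliton solutions
of the Korteweg--de Vries (KdV) equation~\cite{GGKM}. Their limits as $N\to\infty$
were studied by Marchenko~\cite{Mar91} and by Gesztesy, Karwowski and
Zhao~\cite{GKZ}. Hryniv, Melnyk and Mykytyuk~\cite{HMM} parametrized all integrable
reflectionless potentials by their eigenvalues and norming constants and
constructed the corresponding generalized soliton solutions. With these objects
classified, one would like to know whether an almost reflectionless potential is
close to one of them, and how close.

There is a canonical way to measure the amount of reflection. Let $-\vk_j^2$ be the
negative eigenvalues of $T_q$ and let $\|\cdot\|$ be the norm of $L_2(\bR)$. The
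sharp Lieb--Thirring inequality with exponent $3/2$~\cite{LT} says that the
\emph{deficit}
\begin{equation}\label{eq:int.D}
  \cD(q):=\|q\|^2-\frac{16}{3}\sum_j\vk_j^3
\end{equation}
is non-negative. For regular $q$, the Zakharov--Faddeev trace formula~\cite{ZF}
writes $\cD(q)$ as a logarithmic integral of the transmission coefficient. The
deficit vanishes precisely on the closure $\cR_2$ in $L_2(\bR)$ of the set of
$N$-soliton profiles, $N\ge0$ (Lemma~\ref{lem:zero}). The set $\cR_2$ contains all
potentials of~\cite{HMM}. It is infinite-dimensional, so the usual route to
stability of a sharp inequality, through compactness and a spectral gap of the
Hessian~\cite{BE}, is not available.

The earlier results we know of fix the number of solitons. Frank, Gontier and
Lewin~\cite{FGL} identified the optimizers of the finite-rank version of the
inequality as multi-solitons. Orbital stability of an $N$-soliton was proved by
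Maddocks and Sachs~\cite{MS} in $H^N$, by Martel, Merle and Tsai~\cite{MMT} in
$H^1$, and by Alejo, Mu\~noz and Vega~\cite{AMV} in $L_2$. Killip and
Vi\c{s}an~\cite{KV} proved it in $H^{-1}$, uniformly in the positions of the
solitons; see also Laurens~\cite{Lau}. The proofs in~\cite{KV,Lau} use
concentration compactness and give no rate.

Our main result, Theorem~\ref{thm:main}, is the inequality
\begin{equation}\label{eq:int.main}
  \dist(q,\cR_2)^4\le C\,\|q\|^2\,\cD(q)
\end{equation}
with an absolute constant $C$. One always has $\cD(q)\le\dist(q,\cR_2)^2$, and one
might expect these two quantities to be comparable. They are not:
Theorem~\ref{thm:lower} shows that the power $4$ cannot be replaced by any power
less than $5/2$. We do not determine the best power in the interval $[5/2,4]$.

Since~\eqref{eq:int.main} is homogeneous and does not involve $N$, it survives the
thermodynamic limit. Kotani~\cite{Kot} proved that an ergodic potential is
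reflectionless where its Lyapunov exponent vanishes. Theorem~\ref{thm:erg} shows
that if the exponent is only small on the positive half-line, then the potential is
close in mean square to a stationary soliton gas, with a power rate. For the KdV
equation, a solution of unit norm that starts at distance $\delta$ from $\cR_2$
stays within $C\delta^{1/2}$ of $\cR_2$ for all time, and no bound $C\delta^\theta$
with $\theta>4/5$ is possible (Theorem~\ref{thm:KdV}).

The proof of~\eqref{eq:int.main} has two steps. A gradient descent first makes the
gradient of $\cD$ small. At such a point the eigenfunctions nearly solve the
integrable Garnier system~\cite{Gar}, so that near each $x$ the potential resembles
a finite-gap one, possibly with gaps at positive energies. We then lower the
potential by an explicit function $s(x)$ that moves these gaps below zero. The
function $s$ is small because the deficit is small, and the new potential reflects
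little because $s'$ is controlled by the gradient. Together the two steps halve the
deficit, and they can be iterated.

Several ingredients are borrowed. The descent is the argument behind Ekeland's
principle~\cite{Eke}. The gradient of $\cD$ is the radiative part of the
Deift--Trubowitz trace formula~\cite{DT}. The matrix $X$ of
Subsection~\ref{ssec:X} is the standard Lax matrix of the Garnier system. The use of
the cumulative mass matrix of the eigenfunctions in Lemma~\ref{lem:square} follows
Benguria and Loss~\cite{BL} and the recent proofs of the one-dimensional
Lieb--Thirring conjecture by Read and Schulz~\cite{RS} and by OpenAI~\cite{OAI}.

The paper is organized as follows. Section~\ref{sec:prelim} collects the basic
properties of the deficit. Inequality~\eqref{eq:int.main} is proved in
Section~\ref{sec:main}, and Section~\ref{sec:lower} contains the example that
restricts the power. Ergodic potentials are treated in Section~\ref{sec:erg} and
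the KdV equation in Section~\ref{sec:KdV}. Two elementary lemmas are placed in the
appendix.

\section{Preliminaries}\label{sec:prelim}

We denote by $\cQ_2$ and $\cS$ the spaces of real functions in $L_2(\bR)$ and in the
Schwartz class. The set of classical reflectionless (Kay--Moses) potentials,
including $q=0$, is $\cB\subset\cS$, and $\cR_2$ is its closure in $\cQ_2$. For
vectors we put $\langle\xi,\zeta\rangle:=\sum\xi_j\zeta_j$, without conjugation. The
notation $A\lesssim B$ means $A\le CB$ with an absolute constant $C$, and
$A\asymp B$ means $A\lesssim B\lesssim A$. The scaling
$q\mapsto\lambda^2q(\lambda\,\cdot)$ preserves $\cB$ and multiplies both $\|q\|^2$
and $\cD(q)$ by $\lambda^3$.

\subsection{Scattering coefficients and the trace formula}

Let $w$ be a real, absolutely continuous, rapidly decaying function with
$w'\in L_1(\bR)$. For $\myIm k\ge0$, $k\ne0$, the Jost solution $e_+(x,k)$ of
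$-\psi''+w\psi=k^2\psi$ is asymptotic to $e^{ikx}$ at $+\infty$. For real $k$,
\[
  e_+(x,k)=a(k)e^{ikx}+b(k)e^{-ikx}+o(1),\qquad x\to-\infty,
\]
this relation may be differentiated, and $|a|^2=1+|b|^2$. If $b\equiv0$, then
$w\in\cB$; see~\cite{DT,Mar}. The Volterra equation for $e_+$ and one integration
by parts give
\begin{equation}\label{eq:m-asym}
  e_+'(x,k)/e_+(x,k)=ik+O(|k|^{-1}),\qquad |k|\to\infty,
\end{equation}
uniformly in $x$. The Zakharov--Faddeev formula~\cite{ZF} reads
\begin{equation}\label{eq:ZF}
  \cD(w)=\frac{16}{\pi}\int_0^\infty k^2\log|a(k)|\,dk .
\end{equation}
It is classical for $w\in\cS$ and extends to the above class by mollification.
Indeed, the left-hand side is continuous in $L_2$ (Lemma~\ref{lem:convex}). On the
right-hand side dominated convergence applies, since
$|b(k)|\le C\min\{k^{-1},k^{-2}\}$ uniformly along the mollified sequence.

\subsection{The deficit as a sum of squares}\label{ssec:square}

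For $q\in\cS$, the operator $T_q$ has a finite number $N$ of negative eigenvalues,
with normalized eigenfunctions $\psi_j\in\cS$. We set
\[
  K:=\diag\{\vk_1,\dots,\vk_N\},\qquad
  v:=\bigl(\sqrt{2\vk_j}\,\psi_j\bigr)_{j=1}^N,\qquad \rho:=|v|^2,
\]
so that $v''=(K^2+q)v$ and $\int_\bR vv^\top=2K$. Further, we put
\[
  B(x):=K-\int_{-\infty}^x vv^\top,\qquad y:=q+2\rho,\qquad f:=v'-Bv .
\]
Then $-K\le B\le K$ and $B(\mp\infty)=\pm K$.

\begin{lemma}\label{lem:square}
For $q\in\cS$ we have $\cD(q)=\|y\|^2+4\|f\|^2$. In addition,
\begin{equation}\label{eq:apriori}
  \|y\|\le\|q\|,\qquad \|\rho\|\le\|q\|,\qquad \|v'\|\le\|q\|.
\end{equation}
\end{lemma}

\begin{proof}
Integrating the relations
\begin{equation}\label{eq:twoder}
  \langle Bv,v\rangle'=2\langle Bv,v'\rangle-\rho^2,\qquad (\tr B^3)'=-3|Bv|^2
\end{equation}
gives $2\int\langle Bv,v'\rangle=\|\rho\|^2$ and $\|Bv\|^2=\frac23\tr K^3$. The
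equation for $v$ gives $\|v'\|^2=-2\tr K^3-\int q\rho$. Hence
\[
  4\|f\|^2=-\tfrac{16}3\tr K^3-4\int q\rho-4\|\rho\|^2=\cD(q)-\|y\|^2 .
\]
The bounds follow from $\cD(q)\le\|q\|^2$, $2\rho=y-q$ and
$\|v'\|^2\le\|q\|\,\|\rho\|$.
\end{proof}

\begin{lemma}\label{lem:convex}
For $q\in\cS$ and $\varphi\in\cQ_2$,
\begin{equation}\label{eq:descent}
  \cD(q+\varphi)\le\cD(q)+2\int y\varphi+\|\varphi\|^2 .
\end{equation}
The function $\cD^{1/2}$ is $1$-Lipschitz on $\cQ_2$. If the sequences $\vk_j(q)$
are arranged in decreasing order and extended by zeros, then
\begin{equation}\label{eq:eigs}
  \sum_j|\vk_j(q)^3-\vk_j(\wt q)^3|\lesssim(\|q\|+\|\wt q\|)\,\|q-\wt q\|,
  \qquad q,\wt q\in\cQ_2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\Phi(q):=\frac{16}3\sum\vk_j^3$. By Jensen's inequality, $\Phi(q)$ is the
supremum of $\frac{16}3\sum_j(T_q\phi_j,\phi_j)_-^{3/2}$ over finite orthonormal
systems $(\phi_j)$ in $H^1(\bR)$. Thus $\Phi$ is convex. As
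$0\le\Phi(q)\le\|q\|^2$, it is continuous. Testing $\Phi(q+\varphi)$ with the
eigenfunctions of $T_q$, we get
\[
  \Phi(q+\varphi)\ge\frac{16}3\sum_j\Bigl(\vk_j^2-\int\varphi\psi_j^2\Bigr)_+^{3/2}
  \ge\Phi(q)-4\int\rho\varphi,
\]
which is~\eqref{eq:descent}. Since $\|y\|^2\le\cD(q)$, it follows that
$\cD(q+\varphi)^{1/2}\le\cD(q)^{1/2}+\|\varphi\|$, and this extends to $q\in\cQ_2$
by continuity. Consequently,
$|\Phi(q)-\Phi(\wt q)|\le2(\|q\|+\|\wt q\|)\|q-\wt q\|$. Finally, the min-max
principle bounds the sum in~\eqref{eq:eigs} by
$\Phi(\min\{q,\wt q\})-\Phi(\max\{q,\wt q\})$.
\end{proof}

\subsection{Potentials with zero deficit}

\begin{lemma}\label{lem:zero}
A potential $q\in\cQ_2$ belongs to $\cR_2$ if and only if $\cD(q)=0$.
\end{lemma}

\begin{proof}
The deficit vanishes on $\cB$ by~\eqref{eq:ZF}, and hence on $\cR_2$. Conversely,
let $\cD(q)=0$ and take $q_n\in\cS$ converging to $q$. We use the notation of
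Subsection~\ref{ssec:square} for $q_n$ and omit the index. By
Lemma~\ref{lem:square}, $\|y\|$ and $\|f\|$ tend to zero. Solve the system
\[
  \wt B'=-\wt v\,\wt v^\top,\qquad \wt v'=\wt B\wt v,\qquad
  \wt B(0)=B(0),\qquad \wt v(0)=v(0).
\]
The matrix $\wt K^2:=\wt B^2+\wt v\,\wt v^\top$ is constant, so the solution is
global and bounded. Put $u_n:=-2|\wt v|^2$.

The matrix $\wt B$ is monotone, so it has limits at $\pm\infty$, and
$\wt v\in L_2$. Since $\wt v''=(\wt K^2+u_n)\wt v$ and
$\wt v\,\wt v^\top\le\wt K^2$, the non-zero components of $\wt v$ in an eigenbasis
of $\wt K^2$ are eigenfunctions of $T_{u_n}$ with negative eigenvalues. Hence $u_n$
and $u_n'$ decay exponentially. For $k>0$, the logarithmic derivative of
$e^{ikx}\det(\wt B(x)+ik)$ is
$\mu=ik-\langle(\wt B+ik)^{-1}\wt v,\wt v\rangle$, and differentiation gives
$\mu'+\mu^2=u_n-k^2$. We thus have a solution that is asymptotic to a multiple of
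$e^{ikx}$ at both ends, whence $u_n\in\cB$. The relations~\eqref{eq:twoder} for
$\wt B$ and $\wt v$ give
\[
  \|u_n\|^2=\tfrac83\bigl(\tr\wt B(-\infty)^3-\tr\wt B(+\infty)^3\bigr)
  \le\tfrac{16}3\tr\wt K^3 .
\]

Next,
\[
  B(x)^2+v(x)v(x)^\top-K^2=\int_{-\infty}^x(vf^\top+fv^\top).
\]
By the H\"older inequality for Schatten classes, the $\mathfrak S_{3/2}$-norm of the
right-hand side is at most $2(\tr(2K)^3)^{1/6}\|f\|$, which tends to zero. Taking
$x=0$, we get $\limsup\|u_n\|\le\|q\|$. We also see that $v$, $\wt v$ and the
operator norms of $B$, $\wt B$ are bounded uniformly in $x$ and $n$. By Gronwall's
inequality, $|v-\wt v|\to0$ locally uniformly. As $-2\rho=q_n-y\to q$, the sequence
$u_n$ converges to $q$ weakly, and therefore in norm.
\end{proof}

\section{Reflectionless approximation: existence}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $q\in\cQ_2$,
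\[
  \cD(q)^2\le\dist(q,\cR_2)^4\le C\,\|q\|^2\,\cD(q).
\]
\end{theorem}

The first inequality is contained in Lemmas~\ref{lem:convex} and~\ref{lem:zero}.
The second will be derived in Subsection~\ref{ssec:proof} from the following
statement.

\begin{proposition}\label{pro:key}
There is an absolute constant $C_0$ such that for every $q\in\cS$ one can find
$w\in\cQ_2$ with
\[
  \|w-q\|\le C_0\,\cD(q)^{1/3}\|q\|^{1/3},\qquad
  \cD(w)\le C_0\,\|y\|^{4/3}\|q\|^{2/3}.
\]
\end{proposition}

If $N=0$, then $w=0$ will do. Until Subsection~\ref{ssec:proof} we fix $q\in\cS$
with $N\ge1$. The potential $w$ will have the form $w=-2\rho-s$.

\subsection{The Lax matrix}\label{ssec:X}

For $\myRe z>0$, put $R:=(K^2+z)^{-1}$ and
\[
  X(x,z):=\begin{pmatrix} g&h\\ h&p\end{pmatrix},\qquad
  \begin{aligned}
   g&:=1-\langle Rv,v\rangle,\qquad h:=-\langle Rv,v'\rangle,\\
   p&:=z+\rho-\langle Rv',v'\rangle .
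  \end{aligned}
\]
We write $\Delta:=\det X$, $F:=\Delta-z$ and $\wt f:=(K^2-\rho)v-Bv'$. A prime
always denotes differentiation in $x$.

\begin{lemma}\label{lem:algebra}
The following identities hold:
\begin{gather}
  g'=2h,\qquad h'=p+(q-z)g-y,\qquad p'=2(q-z)h,\label{eq:ghp}\\
  f'=\wt f+yv,\qquad \wt f'=(K^2+q)f-yv',\label{eq:ff}\\
  F'=2yh,\qquad F=\langle Rv,\wt f\rangle-\langle Rv',f\rangle.\label{eq:F}
\end{gather}
\end{lemma}

\begin{proof}
Relations~\eqref{eq:ghp} follow from $Rv''=v+(q-z)Rv$, and they imply $F'=2yh$. The
first relation in~\eqref{eq:ff} is immediate. Next,
\[
  BK^2-K^2B=v'v^\top-vv'^\top,
\]
because both sides vanish at $-\infty$ and have the same derivative. Therefore
\begin{align*}
  \wt f'&=(K^2-\rho)v'-\langle v,v'\rangle v-B(K^2+q)v\\
        &=(K^2-2\rho)v'-(K^2+q)Bv,
\end{align*}
which is the second relation in~\eqref{eq:ff}. By~\eqref{eq:ff}, the derivative of
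$\langle Rv,\wt f\rangle-\langle Rv',f\rangle$ is $2yh$. This function and $F$ both
vanish at $-\infty$, so they coincide.
\end{proof}

\subsection{The energy shift}

We define
\begin{equation}\label{eq:s}
  s(x):=\sup_{t>0}\min\Bigl\{2t,\ \frac{8F(x,t)^2}{t}\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:s}
The function $s$ is Lipschitz and rapidly decaying, and it has the following
properties:
\begin{itemize}
\item[(a)] if $t>s(x)/2$, then $X(x,t)$ is positive definite,
  $t/2<\Delta(x,t)<3t/2$, and $h(x,t)^2\le3\rho(x)g(x,t)$;
\item[(b)] for almost every $x$ and all positive $t\ge s(x)$, we have
  $s'(x)^2\lesssim y(x)^2\rho(x)g(x,t)$;
\item[(c)] $s^3\lesssim|f|^3+\rho|f|^2+|\wt f|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Denote the minimum in~\eqref{eq:s} by $\phi_t(x)$. It is at most $4|F(x,t)|$, so
that $s$ decays rapidly by~\eqref{eq:F}. The function $\phi_t$ equals $2t$ outside
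the open set where $|F|<t/2$, and on that set $|\phi_t'|\le16|yh|$. Since $yh$ is
bounded on $\bR\times(0,\infty)$, the function $s$ is Lipschitz.

(a) If $t>s/2$, then $\phi_t<2t$, i.e., $|F|<t/2$. Thus $\det X$ does not vanish on
$(s/2,\infty)$. As $X$ is positive definite for large $t$, it is so on this whole
interval. In particular,
\begin{equation}\label{eq:pos}
  \langle Rv,v\rangle\le\min\{1,\rho/t\},\qquad \langle Rv',v'\rangle\le t+\rho .
\end{equation}
If $t\le2\rho$, then $h^2\le gp\le3\rho g$. If $t\ge2\rho$, then $g\ge1/2$, and
$h^2\le3\rho/2$ by~\eqref{eq:pos} and the Cauchy--Schwarz inequality.

Where $s=0$, assertion (c) is trivial and $s'=0$ almost everywhere, so that (b)
follows from (a). Let now $s(x)>0$. The supremum in~\eqref{eq:s} is then attained at
some $t_*\ge s/2$. By continuity, \eqref{eq:pos} and the non-strict forms of the
inequalities in (a) hold at $t_*$. In particular, $|F(x,t_*)|\le t_*/2$, so that
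$s=8F(x,t_*)^2/t_*$.

(b) The function $\phi_{t_*}$ touches $s$ from below at $x$. If $s$ is
differentiable at $x$, we get $|s'|\le16|FF'|/t_*$, whence
\[
  s'^2\le128\,y^2h(x,t_*)^2\,\frac s{t_*}\le384\,y^2\rho\,g(x,t_*)\,\frac s{t_*}.
\]
The function $g(x,\cdot)$ is increasing and concave, and $g(x,s/2)\ge0$. Hence
$g(x,t_*)s/t_*\le2g(x,s)\le2g(x,t)$.

(c) By~\eqref{eq:F}, \eqref{eq:pos} and $\|R\|\le1/t_*$,
\[
  s=\frac{8F(x,t_*)^2}{t_*}\le16\,\frac{|\wt f|^2+(t_*+\rho)|f|^2}{t_*^2}
  \lesssim\frac{|\wt f|^2+\rho|f|^2}{s^2}+\frac{|f|^2}{s},
\]
and (c) follows.
\end{proof}

\begin{lemma}\label{lem:s-size}
We have $\|s\|^2\lesssim\cD(q)^{2/3}\|q\|^{2/3}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:s}(c) and H\"older's inequality,
\[
  \|s\|^2\lesssim\|f\|^2+\|f\|^{4/3}\|\rho\|^{2/3}+\int|\wt f|^{4/3}.
\]
The first two terms obey the required bound by Lemma~\ref{lem:square}. To treat the
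third, put $G:=q^2+\rho^2+|v'|^2$. This function is positive because the ground
state has no zeros, and $\int G\le3\|q\|^2$ by~\eqref{eq:apriori}. Let $\ell$ be the
function that Lemma~\ref{lem:ell} associates with $G$. Denote by $J(x_0)$ and
$J_1(x_0)$ the intervals with centre $x_0$ and lengths $\ell(x_0)$ and
$\ell(x_0)/2$. We claim that
\begin{equation}\label{eq:local}
  \ell(x_0)^2\int_{J_1(x_0)}|\wt f|^2\lesssim\int_{J(x_0)}(|f|^2+y^2).
\end{equation}

By scaling we may assume that $\ell(x_0)=1$. Then $\int_JG\lesssim1$, and so
$\sup_J|v|\lesssim1$. Take a cut-off function $0\le\chi\le1$ supported in $J$, equal
to $1$ on $J_1$, and with $|\chi'|\lesssim1$. Set $A_1^2:=\int_J(|f|^2+y^2)$ and
$A_2:=\|\chi\wt f\|$. The first relation in~\eqref{eq:ff} gives
$\sup|\chi f|\lesssim A_1+A_2$. Both relations together give
\[
  \langle f,\wt f\rangle'=|\wt f|^2+|Kf|^2+q|f|^2
   +y\langle v,\wt f\rangle-y\langle v',f\rangle .
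\]
We integrate this against $\chi^2$ and discard the term $|Kf|^2\ge0$. The result is
\[
  A_2^2\lesssim A_1A_2+A_1\sup|\chi f|\lesssim A_1(A_1+A_2),
\]
which proves~\eqref{eq:local}.

Since $\ell$ is $1$-Lipschitz, $\ell(x)\asymp\ell(x_0)$ for $x\in J(x_0)$, and
$x\in J_1(x_0)$ whenever $|x-x_0|<\ell(x)/5$. Integration of~\eqref{eq:local}
against $dx_0/\ell(x_0)$ therefore yields $\int\ell^2|\wt f|^2\lesssim\cD(q)$.
Finally,
\[
  \int|\wt f|^{4/3}\le\Bigl(\int\ell^2|\wt f|^2\Bigr)^{2/3}
  \Bigl(\int\ell^{-4}\Bigr)^{1/3}\lesssim\cD(q)^{2/3}\|q\|^{2/3}. \qedhere
\]
\end{proof}

\subsection{Approximate Weyl functions}

Let $\myRe z>s(x)/2$. Since $\myRe(\vk_j^2+z)^{-1}\le(\vk_j^2+\myRe z)^{-1}$, we
have
\[
  \myRe\langle X(x,z)\xi,\xi\rangle\ge\langle X(x,\myRe z)\xi,\xi\rangle>0,
  \qquad \xi\in\bR^2\setminus\{0\}.
\]
Thus $\myRe g>0$, and the equation
\begin{equation}\label{eq:quadr}
  g\mu^2-2h\mu+p=0
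\end{equation}
has no real roots. For real $z$ its roots are complex conjugate. By continuity, for
every $z$ in this half-plane it has one root $\mu_+(x,z)$ in the upper half-plane
and one root $\mu_-(x,z)=\overline{\mu_+(x,\bar z)}$ in the lower one. These roots
are smooth in $x$ and analytic in $z$. With $Y:=g(\mu_+-\mu_-)/(2i)$ we have
$g\mu_\pm-h=\pm iY$ and $Y^2=\Delta$. Differentiating~\eqref{eq:quadr} and
using~\eqref{eq:ghp}, we find that
\[
  (g\mu-h)(\mu'+\mu^2+z-q)+y\mu=0,
\]
that is,
\begin{equation}\label{eq:ric0}
  \mu_\pm'+\mu_\pm^2+z+2\rho=y\Bigl(1\mp\frac{\mu_\pm}{iY}\Bigr).
\end{equation}

For $k$ in the sector $\Sigma:=\{k\ne0\mid0\le\arg k\le\pi/8\}$, we now set
\[
  z:=k^2+s(x),\qquad \lambda_\pm(x,k):=\mu_\pm(x,z),\qquad w:=-2\rho-s .
\]
By~\eqref{eq:ric0}, for almost every $x$,
\begin{equation}\label{eq:ric}
  \lambda_\pm'+\lambda_\pm^2+k^2-w=\cE_\pm
  :=y\Bigl(1\mp\frac{\mu_\pm}{iY}\Bigr)+s'\,\partial_z\mu_\pm .
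\end{equation}
We also put
\[
  t:=\myRe z,\qquad \eta:=\myIm\mu_+(x,t),\qquad \omega:=|y|\sqrt\rho,\qquad
  \beta:=\frac{|\cE_+|+|\cE_-|}{\eta}.
\]

\begin{lemma}\label{lem:err}
For $k\in\Sigma$ and almost every $x$,
\begin{gather}
  \pm\myIm\lambda_\pm\asymp|\lambda_+-\lambda_-|\asymp\eta,\qquad
  |\lambda_--\overline{\lambda_+}|\lesssim\eta,\label{eq:geom}\\
  \beta\lesssim\omega|k|^{-2},\qquad \eta\beta^2\lesssim\omega^2|k|^{-3}.\label{eq:err}
\end{gather}
\end{lemma}

\begin{proof}
We have $t\ge s$, $t\gtrsim|k|^2$ and $|\myIm z|\le t$. Hence $z$ and $\bar z$ lie
at a bounded hyperbolic distance from $t$ in the half-plane $\myRe z>s/2$. We apply
the Schwarz--Pick lemma to $\mu_+$ and to $g$ in that half-plane. This
gives~\eqref{eq:geom} together with
\[
  |\lambda_\pm|\lesssim|\mu_+(x,t)|,\qquad |\partial_z\mu_\pm|\lesssim\eta/t,\qquad
  |g(x,z)|\asymp g(x,t).
\]
By Lemma~\ref{lem:s}(a), $g(x,t)\eta=\Delta(x,t)^{1/2}\asymp\sqrt t$. Therefore
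$|Y|\asymp\sqrt t$ and, as $g(x,t)\le1$, also $\eta\gtrsim\sqrt t$. It now suffices
to show that
\begin{equation}\label{eq:err0}
  |\cE_\pm|^2\lesssim y^2\rho\,\eta\,t^{-3/2}.
\end{equation}

For the second term of $\cE_\pm$, Lemma~\ref{lem:s}(b) gives
\[
  |s'\partial_z\mu_\pm|^2\lesssim y^2\rho\,g(x,t)\,\eta^2t^{-2}
  \lesssim y^2\rho\,\eta\,t^{-3/2}.
\]
To estimate the first term, assume first that $t\le2\rho$. Then
$|\mu_+(x,t)|^2=p(x,t)/g(x,t)\lesssim\rho\eta t^{-1/2}$, and so
\[
  \Bigl|1\mp\frac{\mu_\pm}{iY}\Bigr|^2\lesssim1+\rho\,\eta\,t^{-3/2}
  \lesssim\rho\,\eta\,t^{-3/2}.
\]
If $t\ge2\rho$, then $|1-g(x,z)|\le\rho/t\le1/2$, and $|h(x,z)|^2\le3\rho/2$
by~\eqref{eq:pos}. Hence
\[
  \Bigl|1\mp\frac{\mu_\pm}{iY}\Bigr|^2
  =\frac1{|g|^2}\Bigl|1-g\pm\frac h{iY}\Bigr|^2
  \lesssim\frac\rho t\lesssim\rho\,\eta\,t^{-3/2}.
\]
This proves~\eqref{eq:err0}.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:key}}

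Since $w-q=-y-s$, the bound on $\|w-q\|$ follows from Lemmas~\ref{lem:square}
and~\ref{lem:s-size}. It remains to estimate $\cD(w)$. By Lemma~\ref{lem:s}, $w$
decays rapidly and $w'\in L_1(\bR)$, so that~\eqref{eq:m-asym} and~\eqref{eq:ZF}
apply to it.

\smallskip\noindent\emph{Step 1: a formula for $\log|a|$.}
Let $e_+$ be the Jost solution for $w$, and put $m:=e_+'/e_+$ for $k\in\Sigma$. The
quantity $\myIm(e_+'\overline{e_+})$ equals $k$ if $k$ is real and
$\myIm(k^2)\int_x^\infty|e_+|^2$ otherwise. Hence $m$ is well defined,
$\myIm m>0$, and $m'+m^2+k^2-w=0$. We set
\[
  r:=\frac{m-\lambda_+}{m-\lambda_-},\qquad
  \sigma:=\Bigl|\frac{m-\lambda_+}{m-\overline{\lambda_+}}\Bigr|<1,\qquad
  I(k):=\int_\bR\frac{r\,\cE_-}{\lambda_+-\lambda_-}\,dx .
\]
By~\eqref{eq:geom}, $|m-\lambda_-|\gtrsim\eta$, and thus $|r|\lesssim\sigma$.
Consequently,
\begin{equation}\label{eq:IA}
  |I(k)|\lesssim A(k):=\int_\bR\sigma\beta\,dx\lesssim|k|^{-2}\int_\bR\omega\,dx .
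\end{equation}
By dominated convergence, $I$ is continuous on $\Sigma$ and analytic in its
interior.

For fixed $k$, we have $\lambda_\pm\to\pm ik$ as $|x|\to\infty$. Hence $\sigma\to0$
as $x\to+\infty$. If $k$ is real, then $\lambda_-=\overline{\lambda_+}$,
$\cE_-=\overline{\cE_+}$, and $\sigma\to|b/a|$ as $x\to-\infty$. Integrating the
identity of Lemma~\ref{lem:ric} over the line, we obtain
\begin{equation}\label{eq:loga}
  \log|a(k)|=-\myRe I(k),\qquad k>0 .
\end{equation}

\smallskip\noindent\emph{Step 2: rotation of the contour.}
As $|k|\to\infty$ in $\Sigma$, the functions $g-1$, $h$ and $F$ are $O(|k|^{-2})$
uniformly in $x$. Therefore $\lambda_\pm=\pm ik+O(|k|^{-1})$.
By~\eqref{eq:m-asym}, $r=O(|k|^{-2})$, and so $I(k)=O(|k|^{-4})$. The constants here
depend on $q$, which is harmless. Near the origin, $k^2I(k)$ is bounded
by~\eqref{eq:IA}. Cauchy's theorem, \eqref{eq:ZF} and~\eqref{eq:loga} now give
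\begin{equation}\label{eq:rot}
  \cD(w)\lesssim\int_0^\infty\tau^2A(\tau e^{i\pi/8})\,d\tau .
\end{equation}

\smallskip\noindent\emph{Step 3: the estimate on the ray.}
Let $k=\tau e^{i\pi/8}$, so that $\myIm(k^2)\asymp\tau^2$. We have
$2\myRe(1-\zeta)\ge1-|\zeta|^2$ for every $\zeta\in\bC$. Thus Lemma~\ref{lem:ric}
implies
\[
  \bigl(-\log(1-\sigma^2)\bigr)'\ge
  \frac{\myIm(k^2)\,\sigma^2-\sigma|\cE_+|}{\myIm\lambda_+}.
\]
The function $-\log(1-\sigma^2)$ is non-negative and vanishes at $+\infty$.
Integrating over $(x,\infty)$ and letting $x\to-\infty$, we get
\[
  \int_\bR\tau^2\eta^{-1}\sigma^2\,dx\lesssim A(k).
\]
Put $S:=\{x\mid\omega(x)>\tau^3\}$. We use $\sigma\le1$ on $S$ and the
Cauchy--Schwarz inequality on its complement:
\[
  A(k)\lesssim\int_S\beta\,dx
   +A(k)^{1/2}\Bigl(\int_{\bR\setminus S}\tau^{-2}\eta\beta^2\,dx\Bigr)^{1/2}.
\]
Since $A(k)$ is finite, this and~\eqref{eq:err} yield
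\[
  \tau^2A(k)\lesssim\int_\bR\min\{\omega,\ \omega^2\tau^{-3}\}\,dx .
\]
The integral of this minimum over $\tau>0$ is $\frac32\omega^{4/3}$.
By~\eqref{eq:rot} and~\eqref{eq:apriori},
\[
  \cD(w)\lesssim\int_\bR|y|^{4/3}\rho^{2/3}\,dx
  \le\|y\|^{4/3}\|\rho\|^{2/3}\le\|y\|^{4/3}\|q\|^{2/3}.
\]
This completes the proof. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

\begin{lemma}\label{lem:half}
There are absolute constants $\delta_0,C_1>0$ with the following property. If
$q\in\cS$, $\|q\|\le2$, $\cD(q)\le\delta$ and $0<\delta\le\delta_0$, then there is
$\widehat q\in\cS$ such that $\cD(\widehat q)\le\delta/2$ and
$\|\widehat q-q\|\le C_1\delta^{1/4}$.
\end{lemma}

\begin{proof}
Fix $c>0$ such that $3^{2/3}C_0c^{4/3}\le1/4$, and put $\delta_0:=\min\{1,c^4\}$. As
long as $\|y\|>c\delta^{3/4}$, replace $q$ by $q-y\in\cS$ and recompute $y$.
By~\eqref{eq:descent}, each replacement lowers $\cD$ by at least
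$\|y\|^2\ge c\delta^{3/4}\|y\|$. Therefore the process stops after finitely many
steps, and their total length is at most $c^{-1}\delta^{1/4}\le1$. The final
potential $q_*$ satisfies $\|q_*\|\le3$, $\cD(q_*)\le\delta$ and
$\|y\|\le c\delta^{3/4}$. Proposition~\ref{pro:key} provides $w$ with
$\cD(w)\le\delta/4$ and $\|w-q_*\|\lesssim\delta^{1/3}\le\delta^{1/4}$. We take for
$\widehat q$ a Schwartz function sufficiently close to $w$.
\end{proof}

By continuity and scaling, it is enough to prove the theorem for $q\in\cS$ with
$\|q\|=1$. By Lemma~\ref{lem:zero} we may assume that $\delta:=\cD(q)>0$. Put
$C_2:=C_1/(1-2^{-1/4})$. If $\delta>\min\{\delta_0,C_2^{-4}\}$, the assertion
follows from $\dist(q,\cR_2)\le\|q\|=1$. Otherwise, we apply Lemma~\ref{lem:half}
successively with $\delta$, $\delta/2$, $\delta/4,\dots$ The total displacement is
at most $C_2\delta^{1/4}\le1$, so all iterates have norm at most $2$. They converge
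to a potential $u$ with $\cD(u)=0$ and $\|u-q\|\le C_2\delta^{1/4}$. By
Lemma~\ref{lem:zero}, $u\in\cR_2$, and the theorem is proved. \hfill$\Box$

\section{Reflectionless approximation: a restriction on the power}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Assume that $\alpha>0$ and $C$ are such that
\begin{equation}\label{eq:alpha}
  \dist(q,\cR_2)^\alpha\le C\,\|q\|^{\alpha-2}\,\cD(q)
\end{equation}
for all non-zero $q\in\cQ_2$. Then $\alpha\ge5/2$.
\end{theorem}

The example is a long piece of a Mathieu potential whose first gap contains the
origin. We put $P_\eps(x):=-1+2\eps\cos2x$ and denote by $q_{\eps,L}$ the function
equal to $P_\eps$ on $[0,L]$ and to zero elsewhere, where $L$ is a multiple of
$\pi$. Then $\|q_{\eps,L}\|^2=(1+2\eps^2)L$.

\begin{lemma}\label{lem:ex1}
For small $\eps>0$ and all $L\ge L(\eps)$, we have
$\cD(q_{\eps,L})\lesssim\eps^{5/2}L$.
\end{lemma}

\begin{proof}
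Let $E(\xi)$, $0\le\xi\le1$, be the lowest Bloch eigenvalue of $T_{P_\eps}$ with
quasi-momentum $\xi$. Dirichlet bracketing and the formula for the density of states
of a periodic operator give
\[
  \liminf_{L\to\infty}\frac1L\sum_j\vk_j(q_{\eps,L})^3
  \ge\frac1\pi\int_0^1E(\xi)_-^{3/2}\,d\xi .
\]
Clearly, $E(\xi)\le\xi^2-1$. For $\xi\le1-\eps$, the trial function
$e^{i\xi x}(1-c_+e^{2ix}-c_-e^{-2ix})$ with $c_\pm:=\eps/(4(1\pm\xi))$ yields
\[
  -E(\xi)\ge1-\xi^2+\frac{\eps(c_++c_-)}{1+c_+^2+c_-^2}
  \ge1-\xi^2+\frac{\eps^2}{2(1-\xi^2)}\Bigl(1-\frac{\eps^2}{(1-\xi)^2}\Bigr).
\]
By convexity of the power $3/2$,
\begin{align*}
  \int_0^1E(\xi)_-^{3/2}\,d\xi
  &\ge\frac{3\pi}{16}+\frac{3\eps^2}4\int_0^{1-\eps}
    \Bigl(1-\frac{\eps^2}{(1-\xi)^2}\Bigr)\frac{d\xi}{\sqrt{1-\xi^2}}\\
  &=\frac{3\pi}{16}(1+2\eps^2)-O(\eps^{5/2}),
\end{align*}
and the claim follows.
\end{proof}

\begin{lemma}\label{lem:ex2}
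For small $\eps>0$ and all $L\ge L(\eps)$, we have
$\dist(q_{\eps,L},\cR_2)^2\gtrsim\eps^2|\log\eps|^{-2}L$.
\end{lemma}

\begin{proof}
Take $u\in\cB$. Denote by $\Theta(x,x_0)$ and $\Theta_0(x,x_0)$ the transfer
matrices of $T_u$ and $T_{P_\eps}$ at the energy $z=\eps/2$.

For the potential $u$ we have $y=0$, whence $F=0$ and $s=0$. Thus $X(x):=X(x,z)$ is
positive definite, $\det X=z$, and $\tr X\le2+|u|$. Equations~\eqref{eq:ghp} with
$y=0$ mean that $X(x)=\Theta X(x_0)\Theta^\top$. Therefore
\begin{equation}\label{eq:Theta}
  \|\Theta(x,x_0)\|^2\le\|X(x)\|\,\|X(x_0)^{-1}\|
  \le\frac2\eps\,(2+|u(x)|)(2+|u(x_0)|).
\end{equation}

On the other hand, first-order perturbation theory gives
\[
  -\Theta_0(\pi,0)=I+\frac{\pi\eps}4\begin{pmatrix}0&3\\1&0\end{pmatrix}+O(\eps^2).
\]
This matrix has eigenvalues $e^{\pm\pi\gamma}$ with $\gamma\asymp\eps$, and the
angle between its eigenvectors is bounded below. Hence
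\[
  \|\Theta_0(x,x_0)\|\lesssim e^{\gamma|x-x_0|},\qquad
  \|\Theta_0(x_0+n\pi,x_0)\|\ge e^{n\pi\gamma}.
\]
By Duhamel's formula and Gronwall's inequality, there is an absolute constant
$c_0\in(0,1)$ such that $\int_{x_0}^x|u-P_\eps|\le c_0$ implies
\[
  \|\Theta(x,x_0)-\Theta_0(x,x_0)\|\le\tfrac12e^{\gamma(x-x_0)}.
\]

Let $J$ be an interval of length $(n+1)\pi$ such that $\int_J|u-P_\eps|\le c_0$. We
can choose $x_0$ and $x=x_0+n\pi$ in $J$ with $|u(x_0)|+|u(x)|\lesssim1$.
Then~\eqref{eq:Theta} gives $e^{2n\pi\gamma}\lesssim1/\eps$. This is false for a
suitable $n\asymp\eps^{-1}|\log\eps|$, which does not depend on $u$. For that $n$,
every interval $J$ of length $(n+1)\pi$ satisfies $\int_J|u-P_\eps|^2\ge c_0^2/|J|$.
It remains to sum over disjoint such intervals in $[0,L]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Inequality~\eqref{eq:alpha} for $q_{\eps,L}$ and the two lemmas show that
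$(\eps/|\log\eps|)^\alpha=O(\eps^{5/2})$ as $\eps\to0$.
\end{proof}

\section{Ergodic potentials with small Lyapunov exponent}\label{sec:erg}

Let $q$ be a bounded, real, jointly measurable random potential that is stationary
and ergodic. Denote by $\gamma$ its Lyapunov exponent and by $\nu$ its density of
states measure. We refer to~\cite{PF} for their standard properties. By a
\emph{soliton gas} we mean a stationary random potential that almost surely belongs
to the closure of $\cB$ in $H^{-1}_{\mathrm{loc}}(\bR)$.

\begin{theorem}\label{thm:erg}
There is a jointly stationary pair $(q,u)$, in which $q$ has the given law and $u$
is a soliton gas, such that
\[
  \Bigl(\bE\int_0^1|q-u|^2\,dx\Bigr)^2
  \le C\,\bE\,q(0)^2\int_0^\infty\sqrt E\,\gamma(E)\,dE ,
\]
where $C$ is an absolute constant.
\end{theorem}

We need the ergodic form of~\eqref{eq:ZF}; cf.~\cite{JM}. We include a proof because
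$q$ is not assumed to be smooth.

\begin{lemma}\label{lem:erg}
We have
\[
  \bE\,q(0)^2-\frac{16}3\int E_-^{3/2}\,d\nu(E)
  =\frac8\pi\int_0^\infty\sqrt E\,\gamma(E)\,dE .
\]
\end{lemma}

\begin{proof}
The function $\gamma(k^2)-\myIm k$ is bounded and subharmonic in the upper
half-plane. By the Thouless formula, its Riesz measure is the image of
$\nu|_{(-\infty,0)}$ under the map $E=-\vk^2\mapsto i\vk$, and its boundary values
are $\gamma(k^2)$. The Riesz decomposition at $k=i\tau$, with $\tau$ large, reads
\[
  \gamma(-\tau^2)-\tau=\int_{E<0}\log\frac{\tau-\vk}{\tau+\vk}\,d\nu
  +\frac2\pi\int_0^\infty\frac{\tau\,\gamma(k^2)}{k^2+\tau^2}\,dk .
\]
Write the logarithmic derivative of the solution that decays at $+\infty$ as
$-\tau+n(x)$. Then $\gamma(-\tau^2)=\tau-\bE\,n(0)$, $n=O(1/\tau)$, and
\[
  n(x)=-\int_0^\infty e^{-2\tau t}(q-n^2)(x+t)\,dt .
\]
Hence $2\tau n(0)\to-q(0)$ in mean square, and
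\[
  \gamma(-\tau^2)-\tau=\frac{\bE\,q(0)-\bE\,n(0)^2}{2\tau}
  =\frac{\bE\,q(0)}{2\tau}-\frac{\bE\,q(0)^2}{8\tau^3}+o(\tau^{-3}).
\]
We compare the coefficients of $\tau^{-1}$ and then those of $\tau^{-3}$ in the two
formulae, using monotone convergence in the Poisson integral. This gives
\[
  \frac18\,\bE\,q(0)^2=\frac23\int_{E<0}\vk^3\,d\nu
  +\frac2\pi\int_0^\infty k^2\gamma(k^2)\,dk,
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Denote by $d$ the common value in Lemma~\ref{lem:erg}. Fix a typical realization of
$q$, and let $q_L$ be equal to $q$ on $[0,L]$ and to zero elsewhere. By the ergodic
theorem and Dirichlet bracketing,
\[
  \|q_L\|^2/L\to\bE\,q(0)^2,\qquad \limsup_{L\to\infty}\cD(q_L)/L\le d .
\]
Theorem~\ref{thm:main} provides $u_L\in\cB$ with
$\|q_L-u_L\|^2\lesssim\|q_L\|\,\cD(q_L)^{1/2}+1$.

Let $\mathbb P_L$ be the law of the pair $(q(\cdot+x_0),u_L(\cdot+x_0))$, where
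$x_0$ is uniformly distributed on $[0,L]$. Since $\|u_L\|^2=O(L)$ and
$L_{2,\mathrm{loc}}$ embeds compactly into $H^{-1}_{\mathrm{loc}}$, these laws are
tight on $H^{-1}_{\mathrm{loc}}\times H^{-1}_{\mathrm{loc}}$. Any limit point as
$L\to\infty$ is translation invariant. Its first marginal is the law of $q$, by the
ergodic theorem, and its second marginal is carried by the closure of $\cB$. The
functional $\int_0^1|q-u|^2$ is lower semicontinuous, and its $\mathbb P_L$-mean is
at most $(2\|q_L-u_L\|^2+O(1))/L$. Its mean under the limit law is therefore
$\lesssim(d\,\bE\,q(0)^2)^{1/2}$.
\end{proof}

\section{Stability of soliton solutions of the KdV equation}\label{sec:KdV}

The KdV equation
\begin{equation}\label{eq:KdV}
  u_t-6uu_x+u_{xxx}=0
\end{equation}
is globally well posed in $\cQ_2$~\cite{Bou}. Schwartz solutions preserve $\|u\|$
and the eigenvalues of $T_u$. By continuous dependence on the data
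and~\eqref{eq:eigs}, the same is true of all solutions in $\cQ_2$. In particular,
$\cD$ is conserved.

\begin{theorem}\label{thm:KdV}
For $\theta=1/2$ there is a constant $C$ such that every solution of~\eqref{eq:KdV}
in $\cQ_2$ satisfies
\begin{equation}\label{eq:KdV.stab}
  \sup_{t\in\bR}\dist(u(t),\cR_2)\le C\,\|u(0)\|^{1-\theta}\dist(u(0),\cR_2)^\theta .
\end{equation}
For $4/5<\theta\le1$, no such constant exists.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main} and the conservation laws,
\[
  \dist(u(t),\cR_2)^4\lesssim\|u(0)\|^2\,\cD(u(0))
  \le\|u(0)\|^2\dist(u(0),\cR_2)^2 .
\]

Assume now that~\eqref{eq:KdV.stab} holds with some $\theta\in(0,1]$, and let $u$ be
the solution with $u(0)=q\in\cS$. By the classical theorem on the emergence of
solitons~\cite{Tan,ES}, there is a multi-soliton solution $U$ with the same
eigenvalues such that, for every $c>0$,
\[
  \sup_{x\ge ct}|u(x,t)-U(x,t)|\to0,\qquad t\to+\infty .
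\]
The $L_1$-norm of $U(t)$ is constant. If $c$ is smaller than all soliton speeds,
then the $L_2$-norm of $U(t)$ on $(-\infty,ct)$ tends to zero. Therefore
$\int(u-U)U\,dx\to0$, and
\[
  \|u(t)-U(t)\|^2\to\|q\|^2-\|U(0)\|^2=\cD(q).
\]
We apply~\eqref{eq:KdV.stab} with the initial moment $t$ in place of $0$ and let
$t\to+\infty$. This gives $\dist(q,\cR_2)\le C\|q\|^{1-\theta}\cD(q)^{\theta/2}$. By
continuity, \eqref{eq:alpha} holds with $\alpha=2/\theta$, and
Theorem~\ref{thm:lower} forces $\theta\le4/5$.
\end{proof}

Together with~\eqref{eq:eigs}, the theorem also controls the amplitudes of the
solitons.

\begin{corollary}
Let $U_0\in\cR_2$, $\|U_0\|\le1$ and $\|u(0)-U_0\|\le\delta$, where $0<\delta\le1$.
Then for every $t\in\bR$ there is $U_t\in\cB$ such that
\[
  \|u(t)-U_t\|+\sum_j|\vk_j(U_t)^3-\vk_j(U_0)^3|\lesssim\delta^{1/2}.
\]
\end{corollary}

By~\cite{HMM}, every integrable reflectionless potential is an $L_1$-limit of a
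uniformly bounded sequence in $\cB$, and so belongs to $\cR_2$. After scaling, the
corollary thus applies to all generalized soliton solutions of that paper, with one
and the same constant.

\appendix
\section{Some auxiliary results}

\subsection{A local length scale}

\begin{lemma}\label{lem:ell}
Let $G\in L_1(\bR)$ be positive. Then there is a positive $1$-Lipschitz function
$\ell$ such that
\[
  \int_\bR\ell^{-4}\le2\int_\bR G,\qquad
  \int_{|x-x_0|<\ell(x_0)/2}G(x)\,dx\le32\,\ell(x_0)^{-3},\quad x_0\in\bR .
\]
\end{lemma}

\begin{proof}
Moving from the origin in both directions, choose consecutive intervals $I_n$ with
$|I_n|^3\int_{I_n}G=1$. Their lengths are bounded below, so they cover $\bR$. The
function $\ell(x):=\inf_n(|I_n|+\dist(x,I_n))$ is positive and $1$-Lipschitz, and
\[
  \int\ell^{-4}\le\sum_n\int\frac{dx}{(|I_n|+\dist(x,I_n))^4}
  =\frac53\sum_n|I_n|^{-3}=\frac53\int G .
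\]
If $I_n$ meets the interval $|x-x_0|<\ell(x_0)/2$, then $|I_n|\ge\ell(x_0)/2$. There
are at most four such $I_n$, and the integral of $G$ over each of them is at most
$8\ell(x_0)^{-3}$.
\end{proof}

\subsection{Comparison of solutions of the Riccati equation}

\begin{lemma}\label{lem:ric}
Let $w$ be real, and let $m$ and $\lambda$ be locally absolutely continuous functions
with positive imaginary parts such that
\[
  m'+m^2+k^2-w=0,\qquad \lambda'+\lambda^2+k^2-w=\cE .
\]
Then $\zeta:=(m-\lambda)/(m-\bar\lambda)$ satisfies
\[
  \bigl(-\log(1-|\zeta|^2)\bigr)'
  =2\myRe\frac{\zeta\,\overline{\cE}}{\lambda-\bar\lambda}
  +\frac{\myIm(k^2)}{\myIm\lambda}\,
   \frac{2|\zeta|^2\myRe(1-\zeta)}{1-|\zeta|^2}.
\]
\end{lemma}

\begin{proof}
The function $\bar\lambda$ satisfies the same equation as $\lambda$, with right-hand
side $\overline\cE+2i\myIm(k^2)$. Put $d:=\lambda-\bar\lambda$ and
$\phi:=\overline\cE/d$, so that $\cE/d=-\bar\phi$. Subtracting the equations and
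using $m-\bar\lambda=d/(1-\zeta)$, we get
\[
  \zeta'=-d\zeta+(1-\zeta)(\bar\phi+\zeta\phi)
   +\frac{\myIm(k^2)}{\myIm\lambda}\,\zeta(1-\zeta).
\]
It remains to note that $d$ is purely imaginary and that
\[
  \myRe\bigl[\bar\zeta(1-\zeta)(\bar\phi+\zeta\phi)\bigr]
  =(1-|\zeta|^2)\myRe(\zeta\phi). \qedhere
\]
\end{proof}

\end{document}
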